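\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Removable singularities for Ricci bounds]{Removable singularities for Ricci curvature bounds and Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an incomplete Riemannian $n$-manifold with $\Ric\geq K$ and locally compact metric completion, we show that the completion is a non-collapsed $\RCD(K,n)$ space whenever the $r$-neighbourhood of the added set locally has volume $o(r^2)$. It follows that an isolated singularity of an Einstein 4-manifold is an orbifold point if and only if the ball of radius $r$ around it has volume $o(r^2)$. No Sobolev inequality, non-collapsing or curvature integral is assumed, and both statements fail with $O(r^2)$. The method also shows that singular K\"ahler--Einstein metrics define $\RCD$ spaces. The main tool is a gradient estimate for capillary graphs over incomplete manifolds.
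\end{abstract}

\maketitle

\section{Introduction}

Solutions of geometric equations are often obtained first on the complement of a small set, and one then has to decide whether they extend across it. For harmonic maps from surfaces \cite{SU} and Yang--Mills fields in dimension 4 \cite{U}, finiteness of the energy is enough to remove an isolated singularity. Those proofs rely on elliptic estimates in a fixed smooth background. When the unknown is the Riemannian metric itself, there is no such background, and even the Sobolev inequality near the singular set is in doubt.

In this paper we shall find the optimal volume condition under which a singular set can be removed for a lower Ricci curvature bound, with no information on the shape of the metric near that set. We shall then apply it to isolated singularities of Einstein metrics.

Let $(M,g)$ be a smooth connected Riemannian manifold of dimension $n\geq2$, without boundary and possibly incomplete. We denote by $(X,d)$ its completion with respect to the length distance, and we put
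\begin{equation*}
S=X\setminus M,\qquad \rho=d(\cdot,S).
\end{equation*}
The Riemannian volume, extended by zero on $S$, is a measure $\m$ on $X$. The natural meaning of a lower Ricci bound on $(X,d,\m)$ is the $\RCD(K,n)$ condition, recalled in Section \ref{prelim}.

The basic removable singularity theorem for Einstein metrics is due to Bando--Kasue--Nakajima \cite{BKN}; see also Tian \cite{T} and Smith--Yang \cite{SmY}. It says that an isolated point of $S$ is an orbifold point, provided that the curvature is in $L^{n/2}$, a Sobolev inequality holds, and small balls around the point have volume $O(r^n)$. These hypotheses hold for non-collapsed limits of smooth Einstein metrics with bounded curvature energy. For a singular metric that is not known to be such a limit, they have to be checked by other means.

The passage from $\Ric\geq K$ on $M$ to the $\RCD$ condition on $X$ has been studied under several kinds of extra structure. Stratified spaces were treated by Bertrand--Ketterer--Mondello--Richard \cite{BKMR}, and certain uniformly Euclidean singular metrics by Dai--Wang--Wang--Wei \cite{DWWW}. The works closest to ours are those of Honda \cite{H} and Honda--Sun \cite{HS}. For a singular set of zero capacity, Honda derived the Bochner inequality from compactness of the Sobolev embedding and boundedness of the gradients of eigenfunctions. Honda and Sun gave characterizations of the $\RCD$ property, and of Einstein 4-orbifolds, which involve volume doubling and a Poincar\'e inequality.

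Two obstacles appear when such hypotheses are dropped. The first is that minimizing geodesics may run through $S$, so comparison geometry is not available. The second is that the Bochner formula can only be integrated against a cut-off function, and the error contains a gradient which may blow up like $\rho^{-1}$. The usual remedy is the refined Kato inequality, which allows one to work with $|\nabla u|^{(n-2)/(n-1)}$ for a harmonic function $u$. That device requires $S$ to have codimension larger than $3-\frac1{n-1}$. Our first result reaches codimension 2, including the endpoint.

\begin{thm}\label{thmricci}
Suppose that $\Ric_g\geq Kg$ on $M$, that $X$ is locally compact, and that
\begin{equation}\label{content}
\lim_{r\to0}\ r^{-2}\Vol\big(B\cap\{\rho<r\}\big)=0
\end{equation}
for every bounded set $B\subset M$. Then $\m=\mathcal H^n$, and $(X,d,\m)$ is an $\RCD(K,n)$ space.
\end{thm}

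The condition \eqref{content} cannot be relaxed to boundedness of the quotient. The product of $\R^{n-2}$ with a flat cone of angle larger than $2\pi$ is flat off its edge, but it satisfies no $\RCD$ condition \cite{BKMR}.

The central point of the proof is a Lipschitz bound for solutions of $u-\lambda\Delta u=f$. We obtain it by first solving the nonlinear capillary equation
\begin{equation}\label{cap}
u-\lambda\dv\Big(\frac{\nabla u}{W}\Big)=f,\qquad W=\sqrt{1+|\nabla u|^2}.
\end{equation}
Where $|\nabla u|$ is large, $1/W$ is superharmonic on the graph of $u$. With a suitable test function, the error caused by a cut-off function $\eta$ near $S$ is at most a constant times
\begin{equation}\label{errorintro}
\frac1\delta\int|\nabla\eta|^2\,W^{\delta}\,dV,
\end{equation}
and here $\delta>0$ may be as small as we like. If $\eta$ is a logarithmic cut-off between $\rho=r^2$ and $\rho=r$, and $\delta$ is of order $1/|\log r|$, then \eqref{content} makes \eqref{errorintro} tend to zero. The linear equation is recovered by letting the amplitude of $f$ go to zero.

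Several ingredients here are classical. The equation for $1/W$ is the standard source of gradient estimates for graphs, see e.g. \cite{K,RSS}, and a capillary term was used as a regularization by Schoen--Yau \cite{ScY}. The step from Lipschitz bounds to the Bochner inequality follows the idea of \cite{H}. What we add is the estimate \eqref{errorintro} and its use for the linear problem.

We now come to Einstein metrics. A point $o\in S$ will be called an \emph{isolated singularity} if it has a compact neighbourhood in $X$ containing no other point of $S$. It is an \emph{orbifold point} if some neighbourhood is isometric to the quotient of a ball in $\R^n$, with a smooth invariant metric, by a finite group $\Gamma\subset O(n)$ acting freely on $S^{n-1}$. If $\Gamma$ is trivial, then $g$ extends smoothly across $o$.

\begin{thm}\label{thmeinstein}
Let $(M^n,g)$ be an Einstein manifold and let $o$ be an isolated singularity.

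\smallskip
\noindent{\bf Dimension 4:} The point $o$ is an orbifold point if and only if
\begin{equation}\label{pointcontent}
\lim_{r\to0}\ r^{-2}\Vol B_r(o)=0.
\end{equation}

\smallskip
\noindent{\bf Dimensions $n\geq5$:} The point $o$ is an orbifold point if and only if \eqref{pointcontent} holds and $|\Rm|^{n/2}$ is integrable near $o$.

\smallskip
\noindent{\bf Sharpness:} For every $n\geq3$ there is a flat $n$-manifold with an isolated singularity $o$ which is not an orbifold point, such that $\Vol B_r(o)=cr^2$ for a constant $c>0$.
\end{thm}

Thus in dimension 4 the three hypotheses of \cite{BKN} reduce to a weakened form of the last one. For $n\geq5$ some curvature hypothesis is needed, because there are non-flat Ricci flat cones with smooth link.

The proof of Theorem \ref{thmricci} uses \eqref{content} only to produce cut-off functions. On a K\"ahler variety these can be produced by a cohomological computation instead, which gives the following application.

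\begin{thm}\label{thmkahler}
Let $Z$ be a connected compact normal K\"ahler space of complex dimension $m$, with a smooth K\"ahler form $\omega_0$. Let $\omega=\omega_0+dd^c\varphi$, where $\varphi$ is bounded and $\omega_0$-plurisubharmonic. Suppose that on $Z^{\rm reg}$ the form $\omega$ is a smooth K\"ahler metric with $\Ric\geq K$, and that $\omega\geq c\,\omega_0$ for some $c>0$. Then the completion of $(Z^{\rm reg},\omega)$ is a non-collapsed $\RCD(K,2m)$ space.
\end{thm}

The singular K\"ahler--Einstein metrics on varieties with log terminal singularities \cite{EGZ} have bounded potentials and are smooth on $Z^{\rm reg}$. They satisfy $\omega\geq c\,\omega_0$ by Chen--Chiu--Hallgren--Sz\'ekelyhidi--T\^o--Tosatti \cite{CCHSTT}, so Theorem \ref{thmkahler} applies to them. For these metrics the $\RCD$ property was proved by Sz\'ekelyhidi \cite{Sz} assuming an approximation by constant scalar curvature metrics, and further cases were obtained in \cite{CCHSTT,FGS}. Our argument needs no approximating metrics.

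We make no claim about the smoothness of an Einstein metric across a non-isolated singular set. Cone singularities along divisors are also outside the scope of the method.

Section \ref{prelim} collects the results that we quote and introduces the cut-off functions. The gradient estimates are proved in Section \ref{secgrad}, and Theorem \ref{thmricci} in Section \ref{seccompl}. Section \ref{seceinstein} is devoted to Theorem \ref{thmeinstein}, and Section \ref{seckahler} to Theorem \ref{thmkahler}. The solvability of \eqref{cap} is proved in Appendix \ref{appcap}.

\section{Preliminaries}\label{prelim}

\subsection{Spaces with lower Ricci curvature bounds}
We shall verify the $\RCD$ condition through the following criterion. It was proved in \cite{AGS,EKS,AMS} for the reduced condition $\RCD^*$, which is equivalent to $\RCD$ by \cite{CM,L}.

\begin{thm}\label{criterion}
Let $(X,d)$ be a complete separable length space, and let $\m$ be a Borel measure with full support which is finite on bounded sets. Then $(X,d,\m)$ is an $\RCD(K,n)$ space if the following hold.
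\begin{itemize}
\item[(1)] $\int e^{-Ad(x_0,\cdot)^2}d\m<\infty$ for some $x_0\in X$ and $A>0$.
\item[(2)] The Cheeger energy is a quadratic form.
\item[(3)] Every $u\in W^{1,2}(X)$ with $|\nabla u|\leq1$ has a $1$-Lipschitz representative.
\item[(4)] If $u\in D(\Delta)$ has $\Delta u\in W^{1,2}(X)$, and $0\leq\phi\in D(\Delta)\cap L^\infty$ has $\Delta\phi\in L^\infty$, then
\begin{equation}\label{BE}
\frac12\int|\nabla u|^2\Delta\phi\,d\m\geq\int\phi\Big(\frac{(\Delta u)^2}{n}+\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2\Big)d\m.
\end{equation}
\end{itemize}
\end{thm}

An $\RCD(K,n)$ space is called \emph{non-collapsed} if $\m=\mathcal H^n$. In the next statement, (1) follows from the Bishop--Gromov inequality, (2) from that inequality together with \cite{R,HK}, and (3) is proved in \cite{DG}.

\begin{prop}\label{rcdfacts}
Let $(X,d,\m)$ be an $\RCD(K,n)$ space.
\begin{itemize}
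\item[(1)] For each bounded set $B$ there is $c>0$ with $\m(B_r(x))\geq cr^n$ for $x\in B$ and $r\leq1$.
\item[(2)] If $X$ is compact and $n\geq3$, then $\|u\|_{L^{2n/(n-2)}}\leq C(\|\nabla u\|_{L^2}+\|u\|_{L^2})$ for all Lipschitz functions $u$.
\item[(3)] If $X$ is non-collapsed, then $\m(B_r(x))\leq Cr^n$ for $r\leq1$, and every tangent cone is a metric cone.
\end{itemize}
\end{prop}

\subsection{Einstein metrics}
We need the regularity theory of non-collapsed Einstein limits in its local form, including the codimension 4 theorem of Cheeger--Naber.

\begin{thm}[\cite{A,CC,CN}]\label{codim4}
Let $B_2(x_i)$ be relatively compact balls in smooth Einstein $n$-manifolds with bounded Einstein constants and $\Vol B_1(x_i)\geq c>0$. Suppose that $B_1(x_i)$ converges in the Gromov--Hausdorff sense. Then the singular set of the limit is closed and has Hausdorff dimension at most $n-4$. Its complement is a smooth Einstein manifold, on which the convergence is smooth.
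\end{thm}

We also need the classical removable singularity theorem.

\begin{thm}[Theorem 5.1 of \cite{BKN}]\label{bkn}
Let $o$ be an isolated singularity of an Einstein manifold of dimension $n\geq4$. Suppose that $o$ has arbitrarily small neighbourhoods $U$ with $U\setminus\{o\}$ connected. Suppose also that, for some ball $B$ centered at $o$,
\begin{equation*}
\int_B|\Rm|^{n/2}dV<\infty,\qquad \Vol B_r(o)\leq Cr^n,\qquad \|u\|_{L^{2n/(n-2)}}\leq C\|\nabla u\|_{L^2}
\end{equation*}
for all small $r$ and all Lipschitz $u$ compactly supported in $B$. Then $o$ is an orbifold point.
\end{thm}

\subsection{Cut-off functions}
The property of $(M,g)$ that we actually use is the following.

\begin{defn}\label{defC}
We say that $(M,g)$ satisfies condition $(\mathbf C)$ if bounded sets have finite volume, and there are Lipschitz functions $\eta_j:M\to[0,1]$ and numbers $T_j\to\infty$ such that:
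\begin{itemize}
\item[(a)] $\eta_j\to1$ pointwise, and $\supp\eta_j$ meets each closed bounded subset of $M$ in a compact set;
\item[(b)] $|\nabla\eta_j|\leq e^{T_j}$;
\item[(c)] $T_j\int_B|\nabla\eta_j|^2dV\to0$ for each bounded set $B\subset M$.
\end{itemize}
\end{defn}

\begin{lem}\label{contentC}
If $X$ is locally compact and \eqref{content} holds, then $(M,g)$ satisfies $(\mathbf C)$.
\end{lem}

\begin{proof}
A complete locally compact length space is proper. Hence $B\cap\{\rho\geq r\}$ is relatively compact in $M$ for each bounded $B$ and $r>0$. Together with \eqref{content}, this gives $\Vol B<\infty$. Set
\begin{equation*}
\eta_j=\max\big\{0,\min\{1,\,2+j^{-1}\log\rho\}\big\},\qquad T_j=2j,
\end{equation*}
with $\eta_j=1$ if $S$ is empty. Then (a) and (b) hold. Let $\epsilon_j$ be the supremum of the quotient in \eqref{content} over $r\leq e^{-j}$. Summing over the shells $e^{-k-1}\leq\rho<e^{-k}$, we get
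\begin{equation*}
\int_B|\nabla\eta_j|^2dV\leq\frac1{j^2}\sum_{k=j}^{2j-1}e^{2k+2}\,\epsilon_je^{-2k}=\frac{e^2\epsilon_j}{j}.
\end{equation*}
Since $\epsilon_j\to0$, this proves (c).
\end{proof}

Fix $x_0\in M$ and write $d_0=d(x_0,\cdot)$. For $R\geq1$ put
\begin{equation*}
\zeta_R=\max\big\{0,\min\{1,\,2-d_0/R\}\big\}.
\end{equation*}
Under $(\mathbf C)$ the Lipschitz function $\eta_j\zeta_R$ has compact support in $M$. Let $H^1$ be the Hilbert space of all $u\in L^2(M)$ whose distributional gradient is in $L^2(M)$.

\begin{lem}\label{density}
Assume $(\mathbf C)$. Then $C_c^\infty(M)$ is dense in $H^1$. A bounded nonnegative element of $H^1$ is a limit of uniformly bounded nonnegative functions in $C_c^\infty(M)$.
\end{lem}

\begin{proof}
By truncation and multiplication by $\zeta_R$, it suffices to treat a bounded $u$ with bounded support. Then $\eta_ju\to u$ in $H^1$ by (a) and (c). Each $\eta_ju$ has compact support and can be mollified. All these operations preserve nonnegativity and uniform bounds.
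\end{proof}

Let $\Delta$ be the nonpositive self-adjoint operator associated with the form $\int|\nabla u|^2dV$ on $H^1$, and let $J_\lambda=(1-\lambda\Delta)^{-1}$ for $\lambda>0$. By Lemma \ref{density}, $J_\lambda f$ is the only $u\in H^1$ which solves $u-\lambda\Delta u=f$ in the sense of distributions on $M$.

\section{Gradient estimates on an incomplete manifold}\label{secgrad}

Throughout this section $(M,g)$ satisfies $(\mathbf C)$ and $\Ric\geq K$. We put $\kappa=\max\{-K,0\}$, and $\lambda$ is a positive number with $\lambda\kappa\leq\frac12$.

\subsection{Capillary graphs}
Let $u$ be a smooth solution of \eqref{cap}, and let $\Sigma\subset M\times\R$ be its graph, which we identify with $M$. The inverse of the induced metric is $g^{ik}-W^{-2}u^iu^k$. Therefore
\begin{equation}\label{graphmetric}
dV_\Sigma=W\,dV,\qquad|\nabla^\Sigma\chi|\leq|\nabla\chi|
\end{equation}
for any function $\chi$ on $M$. The upward unit normal is $\nu=(-\nabla u,1)/W$, and the mean curvature is $H=\dv(\nabla u/W)=(u-f)/\lambda$.

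Since the vertical field $\partial_t$ is parallel, the function $v=\langle\nu,\partial_t\rangle=1/W$ satisfies the Jacobi equation
\begin{equation*}
-\Delta_\Sigma v=\big(|A_\Sigma|^2+\Ric_{M\times\R}(\nu,\nu)\big)v+\langle\nabla^\Sigma H,\partial_t\rangle,
\end{equation*}
where $A_\Sigma$ is the second fundamental form. The last term equals $W^{-2}\langle\nabla H,\nabla u\rangle$. Hence
\begin{equation}\label{jacobi}
-\Delta_\Sigma v\geq\frac{\Ric(\nabla u,\nabla u)}{W^3}+\frac{|\nabla u|^2-\langle\nabla f,\nabla u\rangle}{\lambda W^2}.
\end{equation}

The following existence statement holds on every Riemannian manifold, complete or not. Its proof is given in Appendix \ref{appcap}.

\begin{lem}\label{exist}
For each $f\in C^\infty(M)\cap L^2\cap L^\infty$, equation \eqref{cap} has a solution $u\in C^\infty(M)$ with
\begin{equation}\label{energy}
\int_M\Big(2\lambda\frac{|\nabla u|^2}{W}+u^2\Big)dV\leq\int_Mf^2dV.
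\end{equation}
\end{lem}

\subsection{The gradient bound for capillary graphs}
This is the only step in which the full strength of $(\mathbf C)$ is used.

\begin{prop}\label{key}
Let $f$ and $u$ be as in Lemma \ref{exist}, and suppose $|\nabla f|\leq L$ for some $L>0$. Then
\begin{equation*}
|\nabla u|\leq L':=\frac{L}{1-\lambda\kappa}\qquad\text{on }M.
\end{equation*}
\end{prop}

\begin{proof}
Put $v_0=(1+L'^2)^{-1/2}$ and
\begin{equation*}
D=\{|\nabla u|>L'\}=\{v<v_0\}.
\end{equation*}
We have to show that this open set is empty. By \eqref{jacobi} and $W\geq1$,
\begin{equation}\label{super}
-W\Delta_\Sigma v\geq P:=\frac{1-\lambda\kappa}{\lambda}\cdot\frac{|\nabla u|\,(|\nabla u|-L')}{W}>0\qquad\text{on }D.
\end{equation}
On $D$ we also have $W^2\leq(1+L'^{-2})|\nabla u|^2$. So \eqref{energy} gives
\begin{equation}\label{area}
\mathcal A:=\int_DW\,dV<\infty.
\end{equation}

For $0<\delta<1$ define
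\begin{equation*}
G(t)=\Big(1-\frac t{v_0}\Big)+\Big(1-\Big(\frac t{v_0}\Big)^\delta\Big)\quad\text{for }0<t<v_0,\qquad G(t)=0\quad\text{for }t\geq v_0.
\end{equation*}
This function is locally Lipschitz on $(0,\infty)$. Since $v_0\leq1$, on $(0,v_0)$ it satisfies
\begin{equation*}
1-\frac t{v_0}\leq G\leq2,\qquad -G'\geq\max\{1,\ \delta t^{\delta-1}\}.
\end{equation*}
Recalling that $v=1/W$, we obtain
\begin{equation}\label{weight}
\frac{G(v)^2}{|G'(v)|}\,W\leq4\min\Big\{W,\ \frac{W^\delta}{\delta}\Big\}\qquad\text{on }D.
\end{equation}

Let $\chi$ be Lipschitz with compact support in $M$. We integrate $-\Delta_\Sigma v$ against $\chi^2G(v)$ on $\Sigma$. By \eqref{graphmetric}, \eqref{super} and Young's inequality,
\begin{align*}
\int_D\chi^2G(v)P\,dV
&\leq\int_D\Big(\chi^2G'(v)|\nabla^\Sigma v|^2+2\chi G(v)\langle\nabla^\Sigma\chi,\nabla^\Sigma v\rangle\Big)dV_\Sigma\\
&\leq\int_D\frac{G(v)^2}{|G'(v)|}\,|\nabla\chi|^2\,W\,dV.
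\end{align*}
Now take $\chi=\eta_j\zeta_R$ and $B=\{d_0\leq2R\}$, so that $|\nabla\chi|^2\leq2R^{-2}+2|\nabla\eta_j|^2\mathbf 1_B$. We apply the first bound in \eqref{weight} to the first term and the second bound to the second term. This gives
\begin{equation}\label{mainineq}
\int_D\eta_j^2\zeta_R^2\Big(1-\frac v{v_0}\Big)P\,dV\leq\frac{8\mathcal A}{R^2}+\frac8\delta\int_{D\cap B}|\nabla\eta_j|^2W^\delta dV.
\end{equation}

The left hand side does not depend on $\delta$. For large $j$ we choose $\delta=1/T_j$, and we write $\epsilon_j=T_j\int_B|\nabla\eta_j|^2dV$. By H\"older's inequality, (b) of Definition \ref{defC} and \eqref{area},
\begin{align*}
\frac1\delta\int_{D\cap B}|\nabla\eta_j|^2W^\delta dV
&\leq T_j\Big(\int_B|\nabla\eta_j|^2dV\Big)^{1-\delta}\Big(\int_D|\nabla\eta_j|^2W\,dV\Big)^{\delta}\\
&\leq T_j\Big(\frac{\epsilon_j}{T_j}\Big)^{1-\delta}\big(e^{2T_j}\mathcal A\big)^\delta
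=e^2\,(T_j\mathcal A)^{1/T_j}\,\epsilon_j^{1-1/T_j}.
\end{align*}
For fixed $R$ this tends to zero, by (c) of Definition \ref{defC}. Let $j\to\infty$ and then $R\to\infty$ in \eqref{mainineq}. Fatou's lemma yields
\begin{equation*}
\int_D\Big(1-\frac v{v_0}\Big)P\,dV=0.
\end{equation*}
The integrand is positive on the open set $D$, so $D$ is empty.
\end{proof}

\subsection{The gradient bound for the resolvent}

\begin{prop}\label{resolvent}
If $f\in L^2\cap L^\infty$ is $L$-Lipschitz, then $|\nabla J_\lambda f|\leq L/(1-\lambda\kappa)$.
\end{prop}

\begin{proof}
We may assume $L>0$. Suppose first that $f$ is smooth. Let $u_\epsilon$ be a solution given by Lemma \ref{exist} for the datum $\epsilon f$, and put $w_\epsilon=u_\epsilon/\epsilon$. Proposition \ref{key} gives $|\nabla w_\epsilon|\leq L'$. In particular $W_\epsilon=(1+\epsilon^2|\nabla w_\epsilon|^2)^{1/2}$ tends to $1$ uniformly as $\epsilon\to0$. Moreover
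\begin{equation*}
w_\epsilon-\lambda\dv\big(W_\epsilon^{-1}\nabla w_\epsilon\big)=f,
\end{equation*}
and $w_\epsilon$ is bounded in $H^1$ by \eqref{energy}. A weak subsequential limit $w\in H^1$ satisfies $|\nabla w|\leq L'$ and $w-\lambda\Delta w=f$ on $M$. Hence $w=J_\lambda f$.

In general, given a positive continuous function $\tau$ on $M$ and $i\geq1$, there is a smooth $f_i$ with $|f_i-f|\leq\tau/i$ and $|\nabla f_i|\leq L+1/i$, see \cite{AFLR}. We take $\tau\in L^2\cap L^\infty$. Then $J_\lambda f_i\to J_\lambda f$ in $H^1$, and the bound passes to the limit.
\end{proof}

\section{Geometry of the metric completion}\label{seccompl}

In view of Lemma \ref{contentC}, Theorem \ref{thmricci} is a special case of the following result.

\begin{thm}\label{general}
If $(M^n,g)$ satisfies $(\mathbf C)$ and $\Ric\geq K$, then $(X,d,\m)$ is a non-collapsed $\RCD(K,n)$ space.
\end{thm}

We keep the hypotheses and notation of Section \ref{secgrad}. We shall first check conditions (1) and (4) of Theorem \ref{criterion}.

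\subsection{Volume growth}

\begin{lem}\label{growth}
There is $A>0$ such that $\int_Me^{-Ad_0^2}dV<\infty$.
\end{lem}

\begin{proof}
Choose $a>0$ so small that $\{d_0\leq4a\}$ is compact in $M$ and $d_0$ is smooth near $N=\{a\leq d_0\leq3a\}$. For $R>4a$ put $w_\lambda=R-J_\lambda\big((R-d_0)_+\big)$. This function is $C^2$ on $M$, and by Proposition \ref{resolvent},
\begin{equation*}
w_\lambda-\lambda\Delta w_\lambda=\min\{d_0,R\},\qquad|\nabla w_\lambda|\leq1+2\kappa\lambda.
\end{equation*}
As $\lambda\to0$, $J_\lambda$ tends strongly to the identity on $L^2$. Together with the gradient bound, this shows that $w_\lambda\to\min\{d_0,R\}$ locally uniformly on $M$.

Let $h=d_0+(d_0-2a)^2$ and $C_1=\sup_N|\Delta h|$. On $N$ we have $(1-\lambda\Delta)(h+C_1\lambda)\geq d_0$. On $\partial N$ we have $h=d_0+a^2\geq w_\lambda$ for small $\lambda$. The maximum principle gives $w_\lambda\leq h+C_1\lambda$ on $N$. In particular $w_\lambda\leq2a+C_1\lambda$ on the sphere $\{d_0=2a\}$.

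A point with $d_0\geq2a$ is at distance $d_0-2a$ from that sphere. The gradient bound therefore gives $w_\lambda\leq d_0+\lambda(C_1+2\kappa d_0)$ at such a point. By the equation, $\Delta w_\lambda\leq C_1+2\kappa d_0$ on $\{2a<d_0<R\}$. Letting $\lambda\to0$ and then $R\to\infty$, we obtain
\begin{equation}\label{laplace}
-\int_M\langle\nabla d_0,\nabla\phi\rangle\,dV\leq\int_M(C_1+2\kappa d_0)\phi\,dV
\end{equation}
for Lipschitz $\phi\geq0$ with compact support in $M\cap\{d_0>2a\}$. Since $\int_B|\nabla\eta_j|\,dV\to0$ for bounded $B$, replacing $\phi$ by $\eta_j\phi$ shows that \eqref{laplace} also holds when the support is only bounded.

Take $\phi=e^{-Ad_0^2}\alpha(d_0)\zeta_R$, where $\alpha$ is smooth and increases from $0$ on $[0,3a]$ to $1$ on $[4a,\infty)$. We have $|\nabla d_0|=1$ almost everywhere, and $\zeta_R$ is a nonincreasing function of $d_0$. Hence \eqref{laplace} implies
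\begin{equation*}
\int_M(2Ad_0-C_1-2\kappa d_0)\,\phi\,dV\leq\int_M\alpha'(d_0)\,dV<\infty.
\end{equation*}
For large $A$ the bracket is at least $1$ on $\{d_0\geq3a\}$. Now let $R\to\infty$.
\end{proof}

\subsection{The Bochner inequality}

\begin{lem}\label{bochner}
The inequality \eqref{BE} holds for all $u\in D(\Delta)$ with $\Delta u\in H^1$ and all $0\leq\phi\in D(\Delta)\cap L^\infty$ with $\Delta\phi\in L^\infty$.
\end{lem}

\begin{proof}
Fix $\lambda$. Suppose first that $u=J_\lambda f$ with $f\in C_c^\infty(M)$. Then $u$ is smooth on $M$, $\Delta u=(u-f)/\lambda\in H^1$, and $|\nabla u|$ is bounded by Proposition \ref{resolvent}. On $M$ we have
\begin{equation}\label{pointwise}
\tfrac12\Delta|\nabla u|^2\geq|\nabla^2u|^2+F,\qquad F:=\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2\in L^1.
\end{equation}
Multiply by $\chi^2$ with $\chi=\eta_j\zeta_R$, integrate by parts and use Young's inequality. The result is
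\begin{equation*}
\int_M\chi^2|\nabla^2u|^2dV\leq4\int_M|\nabla\chi|^2|\nabla u|^2dV+2\|F\|_{L^1}.
\end{equation*}
As $|\nabla u|$ is bounded, the contribution of $\nabla\eta_j$ tends to zero as $j\to\infty$. Letting $R\to\infty$ afterwards, we find $\nabla^2u\in L^2$. It follows that $|\nabla u|^2\in H^1$.

By Lemma \ref{density} we may now test \eqref{pointwise} with $\phi$. This gives
\begin{equation*}
\frac12\int_M|\nabla u|^2\Delta\phi\,dV=-\frac12\int_M\langle\nabla\phi,\nabla|\nabla u|^2\rangle\,dV\geq\int_M\phi\,\big(|\nabla^2u|^2+F\big)dV,
\end{equation*}
and \eqref{BE} follows from $|\nabla^2u|^2\geq(\Delta u)^2/n$.

For general $u$, put $f=u-\lambda\Delta u\in H^1$ and choose $f_i\in C_c^\infty(M)$ converging to $f$ in $H^1$. Then $u_i=J_\lambda f_i\to u$ in $H^1$, and $\Delta u_i=(u_i-f_i)/\lambda\to\Delta u$ in $H^1$. Since $\phi$ and $\Delta\phi$ are bounded, \eqref{BE} passes to the limit.
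\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{general}]
The space $X$ is a complete separable length space. The measure $\m$ has full support and is finite on bounded sets.

A Lipschitz function $u$ on $X$ with bounded support belongs to $H^1$. Its local Lipschitz constant equals $|\nabla u|$ almost everywhere, because $\m(S)=0$. These functions include $C_c^\infty(M)$, so they are dense in $H^1$. The Cheeger energy is the $L^2$ relaxation of the integral of the squared local Lipschitz constant. Consequently $W^{1,2}(X)=H^1$, with the same energy density and the same Laplacian. This proves (2) of Theorem \ref{criterion}.

If $u\in H^1$ and $|\nabla u|\leq1$, then $u$ has a representative which is $1$-Lipschitz along all curves in $M$. By the definition of $d$, it extends to a $1$-Lipschitz function on $X$. This is (3). Conditions (1) and (4) are Lemma \ref{growth} and Lemma \ref{bochner}. Thus $X$ is an $\RCD(K,n)$ space.

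On $M$ we have $\m=\mathcal H^n$. Let $B$ be a ball in $X$. By (1) of Proposition \ref{rcdfacts} and the Vitali covering lemma, $\mathcal H^n(S\cap B)\leq C\m(U)$ for every open set $U\supset S\cap B$, with $C$ independent of $U$. Since $\m(S)=0$, we get $\mathcal H^n(S)=0$. Hence $\m=\mathcal H^n$ on $X$.
\end{proof}

\section{Analysis at an isolated Einstein singularity}\label{seceinstein}

In this section we shall prove Theorem \ref{thmeinstein}. At an orbifold point the curvature is bounded and $\Vol B_r(o)=O(r^n)$, so the stated conditions are necessary. For the converse, let $o$ be an isolated singularity of an Einstein manifold of dimension $n\geq4$, and assume \eqref{pointcontent}. Near $o$ we have $\rho=d(o,\cdot)$.

\subsection{Volume bounds and the Sobolev inequality}
Two points of $B_r(o)\cap M$ are at distance less than $2r$. They are therefore joined by a curve in $M$ of length less than $2r$, and such a curve stays in $B_{2r}(o)$. So for small $r$ the set $B_r(o)\setminus\{o\}$ lies in a single component of $B_{2r}(o)\setminus\{o\}$. Adding $o$ to this component gives the neighbourhoods required in Theorem \ref{bkn}.

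Choose a compact neighbourhood $\Omega$ of $o$ with smooth boundary and $\Omega\cap S=\{o\}$. Let $\Omega'$ be the component of $\Omega\setminus\{o\}$ which contains a punctured ball around $o$. Double $\Omega'$ along its boundary, if that is nonempty, and smooth the metric near the seam.

The resulting connected manifold has compact completion, obtained by adding at most two points. A small ball around each of them is isometric to a small ball around $o$. Its Ricci curvature is bounded below, since the metric is Einstein outside a compact set. Hence Theorem \ref{thmricci} applies to it. By Proposition \ref{rcdfacts}, there is a small ball $B$ centered at $o$ such that
\begin{equation}\label{ahlfors}
cr^n\leq\Vol B_r(x)\leq Cr^n\qquad\text{for }x\in B\text{ and small }r,
\end{equation}
and
\begin{equation}\label{sobolev}
\|u\|_{L^{2n/(n-2)}}\leq C\|\nabla u\|_{L^2}
\end{equation}
for Lipschitz $u$ compactly supported in $B$. In \eqref{sobolev} the term $\|u\|_{L^2}$ has been absorbed by H\"older's inequality, using that $\Vol B$ is small.

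All hypotheses of Theorem \ref{bkn} are now verified, except the integrability of $|\Rm|^{n/2}$. This proves Theorem \ref{thmeinstein} for $n\geq5$.

\subsection{Finiteness of the curvature energy in dimension 4}
Let $n=4$. We shall bound the energy by the Chern--Gauss--Bonnet formula on annuli, in the same way as in \cite{CN}.

\begin{lem}\label{radial}
On a punctured neighbourhood of $o$ there is a smooth function $b$ such that $b/\rho\to1$ and $|\nabla b|\to1$ at $o$, and
\begin{equation*}
\rho\,|\nabla^2b|+\rho^2|\Rm|\leq C.
\end{equation*}
\end{lem}

\begin{proof}
Let $r_i\to0$. By (3) of Proposition \ref{rcdfacts}, a subsequence of $(X,r_i^{-1}d,o)$ converges to a metric cone. By \eqref{ahlfors}, Theorem \ref{codim4} applies near every point other than the vertex. So the singular set of the punctured cone has Hausdorff dimension at most zero. This set is invariant under dilations, hence it is empty. The punctured cone is thus smooth and Ricci flat, and the convergence to it is smooth. Its link is an Einstein 3-manifold with $\Ric=2$, so the cone is flat.

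Since the sequence $r_i$ was arbitrary, $\rho^2|\Rm|\to0$ at $o$. For the same reason, we can pull back the radial functions of the cones to obtain, for all large $k$, smooth functions $b_k$ on $\{2^{-k-2}<\rho<2^{-k+2}\}$ with
\begin{equation*}
2^k|b_k-\rho|+\big||\nabla b_k|-1\big|\leq\epsilon_k\to0,\qquad|\nabla^2b_k|\leq C2^k.
\end{equation*}
Fix $0\leq\psi\in C_c^\infty((\frac12,2))$ which is positive on $[\frac23,\frac32]$. Dividing the functions $\psi(2^kb_k)$ by their sum gives a partition of unity $\psi_k$ near $o$, with $|\nabla^l\psi_k|\leq C2^{lk}$ for $l=1,2$. Put $b=\sum\psi_kb_k$.

If $x\in\supp\psi_k\cap\supp\psi_l$, then on a ball of radius $c\rho(x)$ around $x$ the difference $b_k-b_l$ is $o(\rho)$ and its Hessian is $O(\rho^{-1})$. Taylor's formula along geodesics gives $|\nabla b_k-\nabla b_l|(x)=o(1)$. The assertions about $b$ follow by differentiating $b=b_l+\sum_k\psi_k(b_k-b_l)$.
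\end{proof}

Fix a small $t_0>0$. The function $b$ has no critical points on $\{0<b\leq t_0\}$. So for $0<t<t_0$ the set $\{t\leq b\leq t_0\}$ is the product of an interval and a closed 3-manifold, and its Euler characteristic is zero. By \eqref{ahlfors} and the coarea formula, there are $t_i\to0$ such that $\{b=t_i\}$ has area at most $Ct_i^3$. By Lemma \ref{radial}, its second fundamental form satisfies $|\mathrm{II}|\leq C/t_i$.

For an Einstein 4-manifold the Chern--Gauss--Bonnet integrand is a positive multiple of $|\Rm|^2$. Therefore
\begin{equation*}
\int_{\{t_i\leq b\leq t_0\}}|\Rm|^2dV\leq C\int_{\{b=t_i\}\cup\{b=t_0\}}\big(|\Rm|\,|\mathrm{II}|+|\mathrm{II}|^3\big)\,d\sigma\leq C,
\end{equation*}
with $C$ independent of $i$. Hence $|\Rm|^2$ is integrable near $o$, and $o$ is an orbifold point by Theorem \ref{bkn}.

\subsection{A flat singularity which is not removable}
Let $n\geq3$. Choose a lattice $\Lambda\subset\R^{n-1}$ such that the $x_1$-axis has dense image in the torus $\mathbb T=\R^{n-1}/\Lambda$. On $M=(0,\infty)\times\mathbb T$ consider the flat metric
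\begin{equation*}
g=dt^2+t^2dx_1^2+dx_2^2+\cdots+dx_{n-1}^2.
\end{equation*}
Given $\epsilon>0$, some segment of the $x_1$-axis, of length $\ell$ say, is $\epsilon$-dense in $\mathbb T$. So for $t\leq1$ the slice $\{t\}\times\mathbb T$ has diameter at most $t\ell+\epsilon$. Thus the diameters of the slices tend to zero with $t$.

It follows that the completion adds a single point $o$, that $d(o,\cdot)=t$, and that closed balls around $o$ are compact. Finally $\Vol B_r(o)=\frac12\Vol(\mathbb T)\,r^2$. This is not $O(r^n)$, so $o$ is not an orbifold point. The proof of Theorem \ref{thmeinstein} is complete. \qed

\section{Singular K\"ahler metrics}\label{seckahler}

In this section we shall prove Theorem \ref{thmkahler}. The manifold $M=Z^{\rm reg}$ is connected, and it has finite volume because $\varphi$ is bounded. By Theorem \ref{general}, it remains to construct the functions $\eta_j$ of Definition \ref{defC}. We may assume that $Z$ is singular, so that $m\geq2$.

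Let $\pi:Y\to Z$ be a resolution which is an isomorphism over $Z^{\rm reg}$, such that $E=\pi^{-1}(Z^{\rm sing})$ is a divisor. We identify $M$ with $Y\setminus E$ and put $\theta=\pi^*\omega_0$. Let $\sigma$ be a section of $\mathcal O(E)$ defining $E$. Fix a smooth Hermitian norm with $|\sigma|\leq1$ and set $\psi=\log|\sigma|^2$. We normalize $d^c$ so that $dd^c\psi=[E]-\Theta$, where $\Theta$ is a smooth closed form on $Y$. Define
\begin{equation*}
\eta_j=\max\big\{0,\min\{1,\,2+\psi/j\}\big\}.
\end{equation*}
These functions have compact support in $M$ and tend to $1$, so (a) of Definition \ref{defC} holds.

\subsection{The pointwise bound}
Fix a Hermitian metric $\omega_Y$ on $Y$. In a local embedding of $Z$, the ratio $\theta^m/\omega_Y^m$ is comparable to the sum of the squared moduli of the $m\times m$ minors of $d\pi$. These minors have no common zero outside $E$. By the Nullstellensatz and compactness, $\theta^m\geq c|\sigma|^{2k}\omega_Y^m$ for some $k$. Since $\theta\leq C\omega_Y$, we get
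\begin{equation*}
\omega\geq c\,\theta\geq c'|\sigma|^{2k}\omega_Y\qquad\text{on }M.
\end{equation*}
Hence $|\nabla\psi|_\omega\leq C|\sigma|^{-k-1}$. On the support of $\eta_j$ we have $|\sigma|\geq e^{-j}$. So (b) holds for large $j$ with $T_j=(k+2)j$.

\subsection{The integral bound}
Choose a smooth nondecreasing function $\beta:\R\to[0,2]$ with $\beta=0$ on $(-\infty,-3]$, $\beta'\geq1$ on $[-2,-1]$, and $\beta=2$ on $[-\frac12,\infty)$. The form $\beta(\psi/j)\,d^c\psi\wedge\omega^{m-1}$ is smooth and compactly supported in $M$. By Stokes' theorem, with a dimensional constant $c_m>0$,
\begin{align*}
c_m\,j\int_M|\nabla\eta_j|^2\,\omega^m&\leq\frac1j\int_M\beta'(\psi/j)\,d\psi\wedge d^c\psi\wedge\omega^{m-1}\\
&=\int_M\beta(\psi/j)\,\Theta\wedge\omega^{m-1}.
\end{align*}
Since $\varphi$ is bounded, the Bedford--Taylor product $(\theta+dd^c\pi^*\varphi)^{m-1}$ is a closed positive current on $Y$. It is cohomologous to $\theta^{m-1}$ and puts no mass on $E$, see \cite{BT}. By dominated convergence, the last integral therefore tends to
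\begin{equation*}
2\int_{Y\setminus E}\Theta\wedge\omega^{m-1}=2\int_Y\Theta\wedge\theta^{m-1}=2\int_E\theta^{m-1}=0.
\end{equation*}
The final equality holds because $Z$ is normal, so that $\dim\pi(E)\leq m-2$. This proves (c), and with it Theorem \ref{thmkahler}. \qed

\appendix
\section{Proof of Lemma \ref{exist}}\label{appcap}

We begin with an interior gradient estimate, obtained by the method of Korevaar \cite{K}.

\medskip
\noindent{\bf Claim.} \emph{Let $u$ be a smooth solution of \eqref{cap} on a Riemannian manifold $U$, with $|u|,|f|\leq\Lambda$ for some $\Lambda>0$. On each compact set $Q\subset U$, the gradient of $u$ is bounded in terms of $Q$, $U$, the metric, $f$, $\lambda$ and $\Lambda$.}

\begin{proof}
Fix $\psi\in C_c^\infty(U)$ with $0\leq\psi\leq1$ and $\psi=1$ on $Q$. Put
\begin{equation*}
h=u-\Lambda+3\Lambda\psi,\qquad z=e^{Ah}-1,
\end{equation*}
with $A>0$ to be chosen. Then $z\leq0$ outside $\supp\psi$, and $z\geq e^{A\Lambda}-1$ on $Q$. So $z/v$ attains a positive maximum $\mu$ at some point $x\in\supp\psi$.

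On $\supp\psi$, the inequality \eqref{jacobi} gives $\Delta_\Sigma v\leq Cv$. We also have $|\Delta_\Sigma h|\leq C$ there. Indeed, $h$ is the restriction to $\Sigma$ of the fixed function $t-\Lambda+3\Lambda\psi$ on $U\times\R$, and $|H|\leq2\Lambda/\lambda$. The function $z-\mu v$ attains its maximum $0$ at $x$. Hence, at $x$,
\begin{equation*}
e^{Ah}\big(A^2|\nabla^\Sigma h|^2-CA\big)\leq\Delta_\Sigma z\leq\mu\Delta_\Sigma v\leq Cz\leq Ce^{Ah}.
\end{equation*}
Fix $A$ so large that this forces $|\nabla^\Sigma h|(x)\leq\frac12$.

If $\nabla u(x)\neq0$, then $\nabla u/(W|\nabla u|)$ is a unit vector for the metric of $\Sigma$. Evaluating $dh$ on it gives $|\nabla u|-3\Lambda|\nabla\psi|\leq\frac12W$ at $x$. In either case $W(x)\leq C$. Therefore $\mu\leq C$, and $W\leq\mu/z\leq C$ on $Q$.
\end{proof}

Suppose next that the manifold is closed. We solve \eqref{cap} with datum $\tau f$, $0\leq\tau\leq1$, by the continuity method, starting from $u=0$. The linearized operator has the form $w\mapsto w-\lambda\dv(a\nabla w)$ with $a$ positive definite, so it is invertible. The maximum principle gives $|u|\leq\sup|f|$. The Claim bounds $|\nabla u|$ uniformly in $\tau$, because its constant depends on $f$ only through $\Lambda$ and $\sup|\nabla f|$. The equation is then uniformly elliptic, and all higher derivatives are bounded by the H\"older gradient estimate and Schauder theory \cite[Chapters 13 and 6]{GT}. So a smooth solution exists for $\tau=1$. Multiplying \eqref{cap} by $u$ and integrating gives \eqref{energy}.

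Finally, let $M$ be noncompact, and exhaust it by smooth relatively compact domains $\Omega_1\Subset\Omega_2\Subset\cdots$. By doubling $\Omega_{k+1}$, we embed $\Omega_k$ isometrically in a closed manifold $M_k$. Let $f_k$ be the product of $f$ with a smooth cut-off function, with values in $[0,1]$, which is supported in $\Omega_k$ and equals $1$ on $\Omega_{k-1}$. Let $u_k$ solve \eqref{cap} on $M_k$ with datum $f_k$.

Then $|u_k|\leq\sup|f|$, and the integral on the left of \eqref{energy}, taken for $u_k$ over $\Omega_k$, is at most $\int_Mf^2dV$. By the Claim and interior elliptic estimates, a subsequence converges smoothly on compact subsets of $M$ to a solution $u$ of \eqref{cap}. Fatou's lemma gives \eqref{energy}. \qed

\end{document}
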